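# A Weyl–von Neumann theorem for C\*-algebras of stable rank one, and real rank zero of corona algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the corona algebra of every σ-unital simple C\*-algebra of stable rank one has real rank zero. No assumption is made on projections, traces, comparison or nuclearity. The result follows from a Weyl–von Neumann theorem that holds for all σ-unital C\*-algebras of stable rank one, including projectionless and non-simple ones. We also show that $K_1(M(A))=0$ whenever such an algebra $A$ has no nonzero unital quotient, and we compute the real rank of $M(A)$ in the simple case. A simple AH algebra of stable rank two shows that the bound on the stable rank is sharp.

## 1. Introduction

Let $M(A)$ be the multiplier algebra of a σ-unital C\*-algebra $A$, and let $Q(A)=M(A)/A$. The question of when $Q(A)$ has real rank zero, as the Calkin algebra does, goes back to Brown and Pedersen [BP] and to work on generalized Weyl–von Neumann theorems. For non-simple $A$ the answer can be negative even if $A$ has real rank zero and trivial K-theory [T]. For simple $A$, the main known positive results cover the following cases.

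* $A$ is purely infinite (Zhang [Z]).
* $A$ has real rank zero and stable rank one (Lin [L1]).
* $A$ has continuous scale, so that $Q(A)$ is purely infinite and simple (Lin [L2]).
* $A=\mathcal Z\otimes\mathcal K$, or more generally $A=B\otimes\mathcal K$ with $B$ unital, separable, $\mathcal Z$-stable, rationally of tracial rank zero and with unique trace (Lin and Ng [LN]).
* $A$ is separable and has strict comparison by traces, projection injectivity and surjectivity, and quasicontinuous scale (Ng [N]). For stable $A$, the last condition means that there are finitely many extremal traces.

Ng and Wang [NW, §3] have also announced forthcoming work of Ng and Thiel. It treats simple *pure* algebras with properly infinite corona, and computes the K-theory of multiplier algebras of simple pure algebras. (Pure means that the Cuntz semigroup is almost unperforated and almost divisible.) K-theory computations in the continuous scale case appear in [GLN].

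Each of these results needs many projections or a comparison hypothesis. We show that stable rank one alone suffices.

**Theorem A.** *Let $A$ be a σ-unital, non-unital, simple C\*-algebra of stable rank one.*

1. *$Q(A)$ has real rank zero.*
2. *Every unitary in $M(A)$ is a norm limit of products $e^{ih}e^{ik}$ with $h,k$ self-adjoint of norm at most $\pi$. Moreover, $K_1(J)=0$ for every closed ideal $J$ of $M(A)$ that properly contains $A$.*
3. *$M(A)$ has real rank zero if $A$ has real rank zero and $K_1(A)=0$. Otherwise $M(A)$ has real rank one.*

A σ-unital simple pure C\*-algebra is purely infinite or has stable rank one ([L3]; see [R, FLL] for the $\mathcal Z$-stable case). Together with [Z], Theorem A therefore shows that **the corona of every σ-unital simple pure C\*-algebra, and in particular of every $\mathcal Z$-stable one, has real rank zero**. The theorem also applies where comparison fails. Examples are the stabilizations of all simple diagonal AH algebras [EHT], including Villadsen algebras of the first type.

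Call $d\in M(A)$ *diagonal* if $d=\sum_n\lambda_np_n$, where $(\lambda_n)$ is a bounded sequence of scalars and the $p_n\in M(A)$ are mutually orthogonal projections with strict sum $1$. We cannot require $p_n\in A$, since $A$ may be projectionless. For $x\in M(A)$, define the *common essential spectrum*
$$\sigma_c(x)=\bigcap_{I}\operatorname{sp}\big(\text{image of $x$ in }Q(A/I)\big).$$
Here $I$ runs over the closed ideals $I\ne A$, and spectra in the zero algebra are empty. For simple $A$, this is the spectrum of $x$ in $Q(A)$.

**Theorem B (Weyl–von Neumann).** *Let $A\neq0$ be σ-unital and of stable rank one. Let $x\in M(A)$ be self-adjoint or unitary, and suppose that $\operatorname{sp}(x)=\sigma_c(x)$ and that this set is connected. For every $\varepsilon>0$ there is a diagonal $d=\sum\lambda_np_n$, with $\lambda_n\in\operatorname{sp}(x)$, such that*
$$x-d\in A,\qquad \|x-d\|<\varepsilon .$$

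Some spectral hypothesis is necessary: a self-adjoint lift of a non-liftable projection of $Q(A)$ is never diagonal modulo $A$. For non-simple $A$, our hypothesis is analogous to the homogeneity condition of Pimsner, Popa and Voiculescu [PPV].

**Theorem C.** *If $A$ is σ-unital, has stable rank one and has no nonzero unital quotient, then $K_1(M(A))=0$.*

**Theorem D.** *There is a separable simple AH algebra of stable rank two whose corona does not have real rank zero.*

We do not settle Thiel's question [T] about simple algebras of real rank zero that are not assumed to have stable rank one.

**Method.** The key step, Lemma 3.1, perturbs a self-adjoint element so that its approximate kernel fits inside an arbitrarily small hereditary subalgebra. A tracial statement of this kind was recently proved by Fu [F] by different methods. Without comparison, tracial smallness would not suffice for us. The lemma lets us push the failure of a positive contraction to be a projection out to infinity. This infinite process is in the spirit of Elliott's argument [E], also used in [LN], but it needs no estimates of exponential length.

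## 2. Conventions and cited results

In Sections 3–6, $A\ne0$ is σ-unital and of stable rank one, and $a_0\in A$ is a strictly positive element of norm one. We regard $M(A)\subset A^{**}$ as acting in the universal representation.

We write $s(b)$ for the support projection of a positive element $b\in A^{**}$, and $\langle b\rangle$ for the closed ideal generated by $b\in A$. For $b\in A_+$ we have $\overline{bAb}=A\cap s(b)A^{**}s(b)$. We use the following elementary fact several times.

**(∗)** If $I_1\subset I_2\subset\cdots$ are closed ideals and $0\le x\in\overline{\bigcup I_n}$, then for each $\gamma>0$ we have $(x-\gamma)_+\in I_n$ for all large $n$.

Stable rank one passes to hereditary subalgebras and matrix algebras. In a unital algebra of stable rank one, isometries are unitary. Besides such standard facts, we use three results.

**[FR, Theorem 4.4].** For every $\varepsilon>0$ there is $\delta>0$ such that, in any C\*-algebra of stable rank one, two self-adjoint contractions whose commutator has norm less than $\delta$ are within $\varepsilon$ of two commuting self-adjoint elements.

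**[P, Theorem 5].** Let $x=v|x|$ be the polar decomposition of a limit of invertible elements in a unital C\*-algebra $B$. Let $\gamma>0$ and $E=1_{(\gamma,\infty)}(|x|)$. Then $wE=vE$ for some unitary $w\in B$.

**[LR, Proposition 4].** If $I$ is a closed ideal of $B$, then $B$ has real rank zero if and only if $I$ and $B/I$ have real rank zero and the boundary map $K_0(B/I)\to K_1(I)$ vanishes.

## 3. Making a kernel small

**Lemma 3.1.** *Let $a,b\in A_+$ be nonzero, and put $C=\overline{aAa}$, $e=s(a)$ and $d=s(b)$. Let $h\in eA^{**}e$ be self-adjoint with $hC\subset C$, and let $M=C^*(C,h,e)$, with unit $e$. Suppose that $h$ is invertible in $M$ modulo the ideal $C\cap\langle b\rangle$.*

*Then there are a self-adjoint $h'\in h+C$ and $y\in A\cap dA^{**}e$ such that $h'^2+y^*y$ is invertible in $M$.*

*Proof.* Put $D=\overline{bAb}$ and $\mathcal R=A\cap dA^{**}e$. Then $\mathcal R$ is a $D$–$M$ bimodule with $\mathcal R\mathcal R^*\subset D$ and $\mathcal R^*\mathcal R\subset C$. Since $bAC\subset\mathcal R$, the closed span of $\mathcal R^*\mathcal R$ contains $C\cap\langle b\rangle$.

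The left ideal $Mh+\operatorname{span}\mathcal R^*\mathcal R$ is therefore dense in $M$, so it contains $e$. It follows that $h^2+Y^*Y$ is invertible for some finite column $Y$ with entries in $\mathcal R$. Adding zeros, we may assume that the length of $Y$ is a power of $2$.

It suffices to show that a column of length $2n$ can be replaced by one of length $n$, at the cost of changing $h$ by a self-adjoint element of $C$.

Put $T=h+iY^*Y\in M$. For a unit vector $\xi$ in the range of $e$,
$$\|Y\xi\|^2=|\operatorname{Im}\langle T\xi,\xi\rangle|\le\|T\xi\|,\qquad \|h\xi\|\le\|T\xi\|+\|Y\|\,\|Y\xi\|.$$
Thus $T$ is bounded below. The same holds for $T^*$, so $T$ is invertible in $M$. Define
$$G=YT^{-1}Y^*\in M_{2n}(D),\qquad S=1-2iG\in M_2(B),\qquad\text{where } B=M_n(D+\mathbb Cd).$$
From $T-T^*=2iY^*Y$ we get $G^*-G=2iG^*G$, and hence $S^*S=1$. As $B$ has stable rank one, $S$ is unitary.

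Replace the entry $S_{21}$ by a nearby invertible element of $B$, and apply the Gram–Schmidt process to the two columns. This gives a unitary $S'\in M_2(B)$ with $\|S'-S\|<1$ and $S'_{21}$ invertible. Put $W=SS'^*$ and $\kappa=i(W-1)(W+1)^{-1}$. Then $\kappa$ is self-adjoint and $W(i-\kappa)=i+\kappa$. Set
$$h'=h+Y^*\kappa Y\in h+C,\qquad Z=(i-\kappa)Y=\begin{pmatrix}Z_1\\ Z_2\end{pmatrix},$$
where $Z_1,Z_2$ are columns of length $n$ over $\mathcal R$.

We have $T=h'+Y^*Z$, and therefore
$$(S+W)Z=2iY-2iGZ=2iYT^{-1}h'.$$
Multiplying by $W^*$ and taking the second block row gives
$$S'_{21}Z_1+(S'_{22}+1)Z_2=Lh'$$
for a bounded operator $L$. Since $S'_{21}$ is invertible, $\|Z_1\xi\|$ is bounded by a constant multiple of $\|h'\xi\|+\|Z_2\xi\|$. The same is then true of $\|T\xi\|$, because $T=h'+Y^*Z$. As $T$ is invertible, so is $h'^2+Z_2^*Z_2$. ∎

## 4. Constructing multiplier projections

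A *transition* is a positive contraction $c\in A^{**}$ such that $f(c)\in A$ for every $f\in C[0,1]$ with $f(0)=f(1)=0$. We write $C_0(0,1)$ for this set of functions. The *defect* of $c$ is the projection
$$\partial c=1_{(0,1)}(c)=s(c-c^2).$$
Every positive contraction in $A$ is a transition.

**Lemma 4.1 (moving the defect).** *Let $c$ be a transition, and let $0\neq b\in A_+$ satisfy $bc=0$ and $(c-c^2-\frac18)_+\in\langle b\rangle$. Put $d=s(b)$. Then there is a transition $c''$ with $\partial c''\le d$ such that $c''-c$ belongs to $A$ and is supported under $\partial c+d$.*

*Proof.* We may assume that $e=\partial c\ne0$. Apply Lemma 3.1 with $a=c-c^2$ and $h=(2c-1)e$. The hypotheses hold because $ha\in C$ and $h^2=e-4a$. We obtain $h'$, $y$ and $0<\delta<1$ with $h'^2+y^*y\ge2\delta^2e$.

Let $\varphi:\mathbb R\to[0,1]$ equal $0$ on $(-\infty,-\delta]$, equal $1$ on $[\delta,\infty)$, and be affine in between. Put
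$$c'=1_{\{1\}}(c)+\varphi(h'),$$
where $\varphi(h')$ is computed in $M$. Modulo $C$ we have $h'=h$ and $h^2=e$. Hence $c'$ is a transition and $c'-c\in C$. The defect of $c'$ is $e'=1_{(-\delta,\delta)}(h')\le e$, so $e'y^*ye'\ge\delta^2e'$.

Let $x=y(c'-c'^2)\in A$ have polar decomposition $V|x|$. Then $V^*V=e'$ and $VV^*\le d$. Since $A\cap e'A^{**}e'=\overline{|x|A|x|}$, we have $Vf(c')\in A$ for all $f\in C_0(0,1)$. Put $V_1=e'$ and $V_2=V$. These partial isometries have orthogonal ranges, so
$$\rho([f_{ij}])=\sum_{i,j}V_if_{ij}(c')V_j^*$$
defines a \*-homomorphism $M_2(C[0,1])\to A^{**}$. It maps $M_2(C_0(0,1))$ into $A$.

Choose a continuous path $\Phi:[0,1]\to M_2$ as follows. On $[0,\frac12]$ let $\Phi(t)=\operatorname{diag}(0,2t)$. On $[\frac12,1]$ let $\Phi$ be a path of projections from $\operatorname{diag}(0,1)$ to $\operatorname{diag}(1,0)$. Define
$$c''=1_{\{1\}}(c')+\rho(\Phi).$$
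The two summands are orthogonal, so $c''$ is a positive contraction. The difference $c''-c'=\rho(\Phi-\operatorname{diag}(t,0))$ lies in $A$ and is supported under $e+d$.

For $f\in C_0(0,1)$ we have $f(\Phi)=\operatorname{diag}(0,\tilde f)$ with $\tilde f\in C_0(0,1)$. Thus $f(c'')=V\tilde f(c')V^*$ lies in $A$ and is supported under $d$. ∎

Let $u\in M(A)$ be unitary and let $\lambda\in\mathbb T$. A *$\lambda$-reservoir* for $u$ is a sequence of mutually orthogonal elements $b_k\in A_+$, $k\ge1$, whose supports $d_k=s(b_k)$ satisfy
$$\|a_0d_k\|+\|(u-\lambda)d_k\|\le2^{-k},\qquad (a_0-2^{-k})_+\in\langle b_k\rangle. \tag{1}$$
Its *support* is $\sum_kd_k\in A^{**}$. A subsequence of a reservoir is a reservoir.

**Lemma 4.2.** *Let $\lambda_1,\dots,\lambda_n\in\sigma_c(u)$, with repetitions allowed. Let $g\in A_+$ satisfy $gm=0$ for some $m\in1+A$. Then there are $\lambda_i$-reservoirs, $1\le i\le n$, whose supports are orthogonal to each other and to $g$.*

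*Proof.* We choose the terms one at a time. Given $\lambda\in\sigma_c(u)$ and $k$, it suffices to find $b\in A_+$ such that $b$ satisfies (1), $gb=0$, and $g+b$ is again annihilated by an element of $1+A$.

For small $\delta>0$, put
$$T=|u-\lambda|^2+a_0^2+|1-m|^2,\qquad y=m(\delta^2-T)_+,\qquad b_0=ya_0y^*\in A_+.$$
Then $gb_0=0$. For each closed ideal $I\neq A$, the image of $y$ in $Q(A/I)$ equals that of $(\delta^2-|u-\lambda|^2)_+$, which is nonzero. So $yA\not\subset I$, and hence $b_0\notin I$. Thus $\langle b_0\rangle=A$.

If $\xi$ is in the range of $(\delta^2-T)_+$, then each of $(u-\lambda)\xi$, $a_0\xi$ and $\xi-m\xi$ has norm at most $\delta\|\xi\|$. Consequently
$$\|a_0s(b_0)\|+\|(u-\lambda)s(b_0)\|\le\frac{5\delta}{1-\delta}.$$
Choose $\delta$ so that this is at most $2^{-k}$. By (∗), $b=(b_0-\gamma)_+$ satisfies (1) for small $\gamma>0$. Finally, $m'=(1-b_0/\gamma)_+\in1+A$ satisfies $bm'=0$ and $gm'=g$. Hence $(g+b)m'm=0$. ∎

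**Lemma 4.3 (completion to a projection).** *Let $c$ be a transition, and let $R$ be the support of a $\lambda$-reservoir for $u$, with $Rc=0$. Then there is a self-adjoint $m\in M(A)$ such that $p=c+m$ is a projection and*
$$1_{\{1\}}(c)\le p\le s(c)+R,\qquad (u-\lambda)m\in A.$$

*Proof.* Put $c_0=c$ and $d_0=\partial c$. By (∗) and (1), any given transition satisfies the ideal condition of Lemma 4.1 with respect to all sufficiently late terms of the reservoir. Passing to a subsequence of the reservoir as we go, we obtain transitions $c_k$ such that

* $\partial c_k\le d_k$;
* $x_k=c_k-c_{k-1}$ lies in $A$ and is supported under $d_{k-1}+d_k$.

The induction can continue because $s(c_k)\le s(c)+d_1+\dots+d_k$, so $c_k$ is orthogonal to all later terms.

The $x_k$ and their partial sums $c_k-c$ are self-adjoint contractions. By (1), both $\sum\|a_0x_k\|$ and $\sum\|(u-\lambda)x_k\|$ are finite. Thus $m=\sum x_k$ converges strictly in $M(A)$, and $(u-\lambda)m\in A$.

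In particular, $c_k\to p=c+m$ strongly. Since $0\le c_k-c_k^2\le d_k$ and $d_k\to0$ strongly, $p$ is a projection. The bounds on $p$ hold because $m$ is supported under $\partial c+R$. ∎

## 5. Proof of Theorem B

We first construct a partition of unity in which at most two members overlap at any point. For a normal element $z$, we denote its spectral projections by square brackets and identify functions on $\operatorname{sp}(z)$ with the corresponding operators.

**Lemma 5.1.** *Suppose that $A$ is non-unital. Let $u\in M(A)$ be unitary, $a\in A$ and $\eta>0$. There are a normal $z\in A$, a continuous partition of unity $g_0,\dots,g_n$ on $\operatorname{sp}(z)$, and $\lambda_1,\dots,\lambda_n\in\operatorname{sp}(u)$ with the following properties. Here $E=[\,|z|>\frac14\,]$ and $v=z|z|^{-1}E$.*

1. *At each point, at most two of the $g_j$ are nonzero.*
2. *If $j\ge1$ and $g_j(\zeta)>0$, then $|\zeta|>\frac14$ and $\big|\zeta/|\zeta|-\lambda_j\big|\le3\eta$.*
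3. *$\|uE-v\|\le\eta$ and $\|[g_0>0]\,a\|\le\eta$.*

*Proof.* Let $K_0=\{|\zeta|\le\frac12\}$. Divide $\{|\zeta|\ge\frac12\}$ by radial rays into $n\ge3$ closed sectors $K_1,\dots,K_n$ of angle less than $\eta$. The set $\Sigma$ of points that lie in three of the $K_j$ is finite and does not contain $0$.

Any normal $z\in A$ can be approximated by normal elements of $A$ whose spectra miss $\Sigma$. To see this, let $\mu\in\Sigma$ and $0<\gamma<|\mu|$, and let $w\in\tilde A$ be the unitary given by [P] for $x=z-\mu$. Since $x$ is normal, $w$ commutes with $1_{(\gamma,\infty)}(|x|)$ and with $\max(|x|,\gamma)$. So
$$z'=\mu+w\max(|x|,\gamma)$$
is normal, $\|z'-z\|\le2\gamma$, and $\mu\notin\operatorname{sp}(z')$. Taking scalar parts in $(z'-z)(|x|-\gamma)_+=0$ shows that $z'\in A$. Since invertibility is an open condition, we can remove the points of $\Sigma$ one after another.

Let $(e_k)$ be an approximate unit of $A$ with $\|[e_k,u]\|\to0$. The elements $ue_k$ are asymptotically normal. Apply [FR] in $\tilde A$, subtract the scalar parts, and use the previous paragraph. This gives normal $z_k\in A$, with spectra missing $\Sigma$, such that $\|z_k-ue_k\|\to0$. Then also $\||z_k|-e_k\|\to0$. For large $k$, the element $z=z_k$ satisfies
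$$\|u|z|-z\|\le\eta/4,\qquad\|(1-|z|)a\|\le\eta/4.$$
Hence $\|uE-v\|\le\eta$ and $\|[\,|z|<\frac34\,]\,a\|\le\eta$. Applying the first inequality to approximate eigenvectors shows that $\zeta/|\zeta|$ is within $\eta$ of $\operatorname{sp}(u)$ whenever $\zeta\in\operatorname{sp}(z)$ and $|\zeta|>\frac14$.

The compact sets $K_j\cap\operatorname{sp}(z)$ have empty triple intersections. Discard those that are empty. Enlarge the others to relatively open sets $U_j$, still with empty triple intersections, such that $U_0\subset\{|\zeta|<\frac34\}$ and each other $U_j$ lies in $\{|\zeta|>\frac14\}$ and in a sector of angle $2\eta$. Let $(g_j)$ be a partition of unity subordinate to $(U_j)$. For $j\ge1$, choose $\lambda_j\in\operatorname{sp}(u)$ within $\eta$ of $\zeta/|\zeta|$ for some $\zeta\in U_j$. ∎

**Proposition 5.2.** *Let $u\in M(A)$ be unitary with $\operatorname{sp}(u)=\sigma_c(u)$. Let $a\in A$ be a contraction and let $\eta>0$. There are finitely many mutually orthogonal projections $r_i\in M(A)$ and points $\mu_i\in\operatorname{sp}(u)$ such that, with $P=\sum r_i$ and $\Delta=\sum\mu_ir_i$,*
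$$uP-\Delta\in A,\qquad\|uP-\Delta\|\le11\eta,\qquad\|(1-P)a\|\le2\eta.$$

*Proof.* Since $\sigma_c(u)\ne\emptyset$, the algebra $A$ is non-unital. Take the data of Lemma 5.1. Put
$$V_j=[g_j=1],\qquad F_{jl}=F_{lj}=[g_jg_l>0]\quad(j\ne l).$$
The $V_j$ and the $F_{jl}$ with $j<l$ are mutually orthogonal and sum to $1$. Below we consider only pairs with $F_{jl}\ne0$. If such a pair has $j,l\ge1$, then $|\lambda_j-\lambda_l|\le6\eta$.

For $j\ge1$ and $0\le l\ne j$, let
$$c_j=(2g_j-1)_+\in A,\qquad c_{jl}=c_jF_{jl}.$$
Then $c_j=V_j+\sum_lc_{jl}$, and the $c_{jl}$ have mutually orthogonal supports. Each $c_{jl}$ is a transition. Indeed, for $f\in C_0(0,1)$, the continuous function $f(c_j)$ vanishes outside the union of the disjoint open sets $\{g_jg_l>0\}$. Its part on each of these sets is therefore continuous on $\operatorname{sp}(z)$, and vanishes at $0$.

Apply Lemma 4.2 with $g=(|z|-\frac14)_+$. For each $c_{jl}$, choose a $\lambda_j$-reservoir with support $R_{jl}$. For $1\le j<l$, choose a further $\lambda_j$-reservoir with support $R'_{jl}$. All these supports are orthogonal to each other and to $E$. Put
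$$\hat E=E+\sum R_{jl}+\sum R'_{jl},\qquad N=v+\sum\lambda_jR_{jl}+\sum\lambda_jR'_{jl}.$$
After discarding initial terms of the finitely many reservoirs, we have
$$\|u\hat E-N\|\le2\eta. \tag{2}$$

*The first family of projections.* Lemma 4.3 gives projections
$$p_{jl}=c_{jl}+m_{jl}\le s(c_{jl})+R_{jl},$$
with $m_{jl}\in M(A)$ and $(u-\lambda_j)m_{jl}\in A$. For $j\ge1$, define
$$p_j=V_j+\sum_lp_{jl}=c_j+\sum_lm_{jl}.$$
The first expression shows that the $p_j$ are mutually orthogonal projections. The second shows that $p_j\in M(A)$ and $(u-\lambda_j)p_j\in A$.

We have $p_j\le G_j:=[g_j>\frac12]+\sum_lR_{jl}$. The $G_j$ are mutually orthogonal, commute with $N$, and satisfy $\|(N-\lambda_j)G_j\|\le3\eta$. Therefore
$$\Big\|\sum_j(N-\lambda_j)p_j\Big\|\le3\eta. \tag{3}$$

*The second family.* For $1\le j<l$, put
$$x_{jl}=\Big(1-\sum_ip_i\Big)F_{jl}=(1-p_{jl}-p_{lj})F_{jl}.$$
We claim that $x_{jl}\in A$. The element $m_{jl}$ is supported under $F_{jl}+R_{jl}$, and $(F_{jl}+R_{jl})(1-g_0)=F_{jl}$. So $m_{jl}F_{jl}=m_{jl}(1-g_0)$, and likewise for $m_{lj}$. Since $1-g_0\in A$, we get
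$$x_{jl}=2\min(g_j,g_l)-(m_{jl}+m_{lj})(1-g_0)\in A.$$

The support of $x_{jl}x_{jl}^*$ lies under $F_{jl}+R_{jl}+R_{lj}$ and is orthogonal to every $p_i$. Apply Lemma 4.3 to $\min(1,\eta^{-2}x_{jl}x_{jl}^*)\in A$ and $R'_{jl}$. We obtain a projection $q_{jl}\in M(A)$, orthogonal to every $p_i$, such that
$$(u-\lambda_j)q_{jl}\in A,\qquad\|(1-q_{jl})x_{jl}\|\le\eta,$$
$$q_{jl}\le H_{jl}:=F_{jl}+R_{jl}+R_{lj}+R'_{jl}.$$
The $H_{jl}$ are mutually orthogonal, commute with $N$, and satisfy $\|(N-\lambda_j)H_{jl}\|\le6\eta$. Therefore
$$\Big\|\sum_{1\le j<l}(N-\lambda_j)q_{jl}\Big\|\le6\eta. \tag{4}$$

*Conclusion.* Let the $r_i$ be the projections $p_j$ and $q_{jl}$, each with the scalar $\lambda_j$. Then $uP-\Delta\in A$. Since $P\le\hat E$, the estimates (2)–(4) give $\|uP-\Delta\|\le11\eta$.

Finally, $[g_0=0]=\sum_{j\ge1}V_j+\sum_{1\le j<l}F_{jl}$, so
$$(1-P)[g_0=0]=\sum_{1\le j<l}(1-q_{jl})x_{jl}.$$
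The summands lie in the orthogonal corners given by the $H_{jl}$, so the sum has norm at most $\eta$. By Lemma 5.1(3), $\|(1-P)a\|\le2\eta$. ∎

**Proof of Theorem B.** First let $x=u$ be unitary and put $X=\operatorname{sp}(u)$. If $X$ is a point, there is nothing to prove. Otherwise $X$ is a closed arc or the whole circle.

Take $P$ and $\Delta$ from Proposition 5.2. Since $u^*P-\Delta^*=u^*(\Delta-uP)\Delta^*$, the element $Pu-\Delta$ also lies in $A$ and has norm at most $11\eta$. Hence
$$\Delta+(1-P)u(1-P)$$
differs from $u$ by an element of $A$ of norm at most $22\eta$. For small $\eta$, take its unitary polar part, and then apply by functional calculus a fixed retraction onto $X$ of a neighbourhood of $X$ in $\mathbb T$. Neither operation changes the summand $\Delta$ or the image in $Q(A)$.

Put $A_1=(1-P)A(1-P)$, so that $M(A_1)=(1-P)M(A)(1-P)$. We have obtained a unitary $u_1\in M(A_1)$ with
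$$\operatorname{sp}(u_1)\subset X,\qquad u-(\Delta+u_1)\in A.$$
Both $\|u-(\Delta+u_1)\|$ and $\|(1-P)a\|$ can be made arbitrarily small.

The pair $(A_1,u_1)$ again satisfies the hypotheses. Indeed, $A_1$ is σ-unital and of stable rank one. Let $I\ne A$ be a closed ideal. In $Q(A/I)$, the image of $u$ has spectrum $X$ and is the direct sum of the images of $\Delta$ and $u_1$. Since $\Delta$ has finite spectrum and $X$ has no isolated points, the image of $u_1$ has spectrum $X$ in the corner cut out by $1-P$. This corner is $Q(A_1/(A_1\cap I))$. Every proper closed ideal of $A_1$ has the form $A_1\cap I$. Thus $A_1\ne0$ and $\sigma_c(u_1)=X$.

Now iterate. Let $f_n$ be the unit of the corner that remains after $n$ steps, with $f_0=1$. At step $n$, take $a=f_{n-1}a_0^2f_{n-1}$. We obtain unitaries
$$w_n=\Delta_1+\dots+\Delta_n+u_n,\qquad w_0=u,$$
such that
$$w_n-w_{n-1}\in A,\qquad\|w_n-w_{n-1}\|<2^{-n}\varepsilon,\qquad\|f_na_0\|<2^{-n}.$$
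So $f_n\to0$ strictly, and the projections occurring in the $\Delta_n$ have strict sum $1$. The norm limit of $(w_n)$ is therefore the diagonal element $d=\sum_n\Delta_n$. It satisfies $u-d\in A$ and $\|u-d\|<\varepsilon$.

If $x$ is self-adjoint, rescale so that $\|x\|\le1$. Apply the unitary case to $e^{ix}$ with a sufficiently small tolerance, and take the continuous logarithm on the arc $\operatorname{sp}(e^{ix})$. ∎

## 6. Proofs of Theorems A and C

**Proof of Theorem A(1).** Let $h\in M(A)$ be self-adjoint and let $\varepsilon>0$. Bars denote images in $Q(A)$. We find an invertible self-adjoint element within $\varepsilon$ of $\bar h$. If some $t\in[-\varepsilon,\varepsilon]$ is not in $\operatorname{sp}(\bar h)$, take $\bar h-t$.

Otherwise, let $g(t)=\max(-\varepsilon,\min(t,\varepsilon))$. Since $A$ is simple,
$$\operatorname{sp}(g(h))=\sigma_c(g(h))=[-\varepsilon,\varepsilon].$$
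Theorem B gives a self-adjoint diagonal $d=\sum\lambda_np_n$ with $\bar d=g(\bar h)$. Put
$$w=\sum_{\lambda_n\ge0}p_n-\sum_{\lambda_n<0}p_n\in M(A).$$
This is a self-adjoint unitary with $wd=|d|$, so $\bar w\,g(\bar h)=|g(\bar h)|$. Multiplying on the right by $\max(1,|\bar h|/\varepsilon)$ gives $\bar w\bar h=|\bar h|$. Hence
$$\bar w(\bar h+\varepsilon\bar w)=|\bar h|+\varepsilon,$$
and $\bar h+\varepsilon\bar w$ is invertible. ∎

The next lemma does not require simplicity.

**Lemma 6.1.** *Let $u\in M(A)$ be unitary and let $\lambda\in\sigma_c(u)$. There is a self-adjoint $k\in M(A)$ with $\|k\|\le\pi$, $(u-\lambda)k\in A$ and $\sigma_c(ue^{ik})=\mathbb T$.*

*Proof.* Take a $\lambda$-reservoir $(b_n)$. By (∗), there are $\gamma_n>0$ such that $b_n'=(b_n-\gamma_n)_+$ generates an ideal containing $(a_0-2^{1-n})_+$. Let $(\theta_n)$ be dense in $[-\pi,\pi]$, and put
$$k=\sum_n\theta_n\min(1,b_n/\gamma_n).$$
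By (1), the sum converges strictly and $(u-\lambda)k\in A$. Also $e^{ik}b'_n=e^{i\theta_n}b_n'$.

Let $I\ne A$ be a closed ideal. Then $b_n'\notin I$ for large $n$. Let $\beta_n$ be the image of $b_n'$ in $A/I$, normalized to have norm one. By (1), $\beta_n\to0$ strictly and
$$\|(ue^{ik}-\lambda e^{i\theta_n})\beta_n\|\le2^{-n}.$$
Every $\mu\in\mathbb T$ is a cluster point of $(\lambda e^{i\theta_n})$. Hence $ue^{ik}-\mu$ has no left inverse in $Q(A/I)$. ∎

Every diagonal unitary equals $e^{ih}$ for a diagonal self-adjoint $h$ with $\|h\|\le\pi$. Lemma 6.1 and Theorem B therefore give the following.

**(†)** If $\sigma_c(u)\ne\emptyset$, then $u$ is a norm limit of products $e^{ih}e^{-ik}$ with $h,k$ self-adjoint of norm at most $\pi$. In particular, $u$ is homotopic to $1$.

**Proof of Theorem C.** Let $u\in M_n(M(A))$ be unitary. Since $Q(A/I)\ne0$ for every closed ideal $I\ne A$, the unitary $u\oplus1\in M(M_{n+1}(A))$ has $1$ in its common essential spectrum. By (†), $[u]=0$. ∎

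**Proof of Theorem A(2).** As $A$ is simple and non-unital, $\sigma_c(u)$ is never empty. So (†) gives the first assertion.

Let $J\supsetneq A$ and let $u\in1+J$ be unitary. If $u\in1+A$, multiply it by $e^{ig}$ for a small self-adjoint $g\in J\setminus A$. Thus, up to homotopy, we may assume that $\sigma_c(u)$ contains some $\lambda\ne1$. Take $k$ from Lemma 6.1. Then $k\in J$, because
$$(1-\lambda)k=(u-\lambda)k-(u-1)k.$$

Theorem B gives a diagonal unitary $d\in ue^{ik}+A\subset1+J$ with $\|ue^{ik}-d\|<1$. Write $d=e^{ih}$ with $h$ diagonal and self-adjoint and $\|h\|\le\pi$. Since $|h|\le\frac\pi2|d-1|$, we have $h\in J$. Hence $u$ is homotopic to $1$ through unitaries in $1+J$. The same argument applies to $M_n(J)\subset M(M_n(A))$, so $K_1(J)=0$. ∎

**Proof of Theorem A(3).** Since $K_1(M(A))=0$, the boundary map $K_0(Q(A))\to K_1(A)$ is surjective. By part (1) and [LR], $M(A)$ has real rank zero exactly when $A$ has real rank zero and $K_1(A)=0$.

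It remains to approximate an arbitrary self-adjoint pair $(h,k)$ by self-adjoint pairs that generate $M(A)$ as a left ideal. By part (1), we may assume that $h$ is invertible modulo $A$. Choose a real continuous function $f$, equal to $1$ near $0$, such that $e=f(h)\in A$. Then $h+ie$ is invertible and $h+A=(h+ie)(1+A)$. By stable rank one, the invertible elements are dense in $h+A$.

Write $1-e=hg(h)$ with $g$ real and continuous. Then $k=k_0+hmh$, where
$$k_0=k-(1-e)k(1-e)\in A,\qquad m=g(h)kg(h).$$
Approximate $h+ik_0$ by an invertible element $h'+ik'$, with $h',k'$ self-adjoint. The pair $(h',\,k'+h'mh')$ approximates $(h,k)$. The left ideal it generates contains $h'+ik'$, and so equals $M(A)$. ∎

## 7. Proof of Theorem D

We use a non-unital variant of Villadsen's construction and his Euler class method [V].

**The algebra.** We define compact manifolds $Y_j$ and Hermitian vector bundles $E_j$ over $Y_j$ of rank $r_j=\dim_{\mathbb C}Y_j$. Let $Y_1=\mathbb{CP}^1$, and let $E_1=L_1$ be its tautological line bundle. Put
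$$Y_{j+1}=Y_j\times\mathbb{CP}^{r_j}\times\mathbb{CP}^1,\qquad E_{j+1}=E_j\oplus(\mathbb C^{r_j}\otimes H_j)\oplus L_{j+1},$$
where $H_j$ and $L_{j+1}$ are the tautological line bundles of the two new factors. We suppress pullbacks from the notation.

Let $X_j=[-1,1]\times Y_j$, with first coordinate $t$, and let $A_j$ be the algebra of continuous sections of $\operatorname{End}E_j$ over $X_j$. Choose $x_j\in X_j$ so that, for each $i$, the projections of the points $x_j$, $j\ge i$, are dense in $X_i$. Identify the fibre of $E_j$ at $x_j$ with $\mathbb C^{r_j}$, and embed $A_j$ in $A_{j+1}$ by
$$f\longmapsto f\oplus(f(x_j)\otimes1)\oplus0.$$
Let $A$ be the inductive limit. Every nonzero element of $A_i$ is nowhere zero, hence full, in all sufficiently late $A_j$. So $A$ is simple.

The non-injective $2r\times r$ complex matrices form a finite union of submanifolds of real codimension at least $2r+2$. Since $\dim X_j=2r_j+1$, general position shows that the everywhere injective maps $E_j\to E_j\oplus E_j$ are dense. Thus each $A_j$ has stable rank at most two, and so does $A$. By Theorem A, the stable rank is exactly two once we show that $Q(A)$ does not have real rank zero.

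**The obstruction.** Let $e_n\in A_n\subset A$ be the projection onto $L_n$. The $e_n$ are mutually orthogonal and have strict sum $1$. Put $h_n=te_n\in A_n$ and $h=\sum_nh_n\in M(A)$.

Suppose that $Q(A)$ has real rank zero. Then there is a self-adjoint $k\in M(A)$, invertible modulo $A$, with $\|k-h\|<1$. Since $e_n\to0$ strictly, $e_nk^2e_n$ is invertible in $e_nAe_n$ for some $n$. We can approximate $ke_n$ by $ae_n$ with $a\in A_j$ self-adjoint and $j>n$. So we may choose such an $a$ with
$$e_na^2e_n\text{ invertible in }e_nA_je_n,\qquad\|ae_n-h_n\|<1.$$

Write $E_j=L_n\oplus F$, where $F$ is the sum of the other summands. On $L_n$, the element $e_n$ acts as $1$ and $h_n$ acts as $t$. The restriction of $a$ to $L_n$ has two components: a real function $\alpha$ with $|\alpha-t|<1$, and a section $\sigma$ of $W=\operatorname{Hom}(L_n,F)$. They have no common zero, since $e_na^2e_n$ is invertible.

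The Euler class $e(W)\in H^*(Y_j)$ is nonzero. To see this, fix the coordinate in the factor $\mathbb{CP}^1$ that carries $L_n$. On the remaining product, $W\cong F$ is the sum of the $L_i$, $i\ne n$, and the $H_i^{\oplus r_i}$. Its Euler class is, up to sign, the product of the top-degree generators of the factors.

Pull back the Thom classes of $\mathbb R$ and $W$ by $\alpha$ and $\sigma$. This gives classes in $H^1(X_j,\{\alpha\ne0\})$ and $H^*(X_j,\{\sigma\ne0\})$. The two open sets cover $X_j$, so the product of these classes is zero.

On the other hand, $\alpha>0$ where $t=1$, and $\alpha<0$ where $t=-1$. So the image of the product in $H^*(X_j,\{\pm1\}\times Y_j)$ is the cross product of $e(W)$ with a generator of $H^1([-1,1],\{\pm1\})$. This is nonzero by the Künneth theorem, a contradiction. ∎

## References

[BP] L. G. Brown, G. K. Pedersen, *C\*-algebras of real rank zero*, J. Funct. Anal. 99 (1991).

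[E] G. A. Elliott, *Derivations of matroid C\*-algebras, II*, Ann. of Math. 100 (1974).

[EHT] G. A. Elliott, T. M. Ho, A. S. Toms, *A class of simple C\*-algebras with stable rank one*, J. Funct. Anal. 256 (2009).

[F] X. Fu, *From stable rank one to real rank zero: a note on tracial approximate oscillation zero*, arXiv:2512.23911.

[FLL] X. Fu, K. Li, H. Lin, *Tracial approximate divisibility and stable rank one*, J. London Math. Soc. 106 (2022).

[FR] P. Friis, M. Rørdam, *Almost commuting self-adjoint matrices — a short proof of Huaxin Lin's theorem*, J. Reine Angew. Math. 479 (1996).

[GLN] J. Gabe, H. Lin, P. W. Ng, *Extensions of C\*-algebras*, arXiv:2307.15558.

[L1] H. Lin, *Exponential rank of C\*-algebras with real rank zero and the Brown–Pedersen conjectures*, J. Funct. Anal. 114 (1993).

[L2] H. Lin, *Simple corona C\*-algebras*, Proc. Amer. Math. Soc. 132 (2004).

[L3] H. Lin, *Strict comparison and stable rank one*, J. Funct. Anal. (2025).

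[LN] H. Lin, P. W. Ng, *The corona algebra of the stabilized Jiang–Su algebra*, J. Funct. Anal. 270 (2016); arXiv:1302.4135.

[LR] H. Lin, M. Rørdam, *Extensions of inductive limits of circle algebras*, J. London Math. Soc. 51 (1995).

[N] P. W. Ng, *Real rank zero for purely infinite corona algebras*, Rocky Mountain J. Math. 52 (2022).

[NW] P. W. Ng, C. Wang, *A note on purely infinite corona algebras and extensions*, arXiv:2602.20591.

[P] G. K. Pedersen, *Unitary extensions and polar decompositions in a C\*-algebra*, J. Operator Theory 17 (1987).

[PPV] M. Pimsner, S. Popa, D. Voiculescu, *Homogeneous C\*-extensions of $C(X)\otimes K(H)$, Part I*, J. Operator Theory 1 (1979).

[R] M. Rørdam, *The stable and the real rank of $\mathcal Z$-absorbing C\*-algebras*, Internat. J. Math. 15 (2004).

[T] H. Thiel, *Real rank of some multiplier algebras*, arXiv:2402.01022.

[V] J. Villadsen, *On the stable rank of simple C\*-algebras*, J. Amer. Math. Soc. 12 (1999).

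[Z] S. Zhang, *Certain C\*-algebras with real rank zero and their corona and multiplier algebras, Part I*, Pacific J. Math. 155 (1992).
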